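\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newcommand{\sm}{\mathrm{Sm}}
\renewcommand{\AA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathrm H}
\newcommand{\sH}{\mathcal H}
\newcommand{\RG}{\mathbf R\Gamma}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}
\numberwithin{equation}{thm}

\title{Strict $\AA^1$-invariance over a base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, over a noetherian scheme of dimension $d$, a Nisnevich sheaf of abelian groups is strictly $\AA^1$-invariant as soon as its cohomology is $\AA^1$-invariant in degrees $\leq d+1$. In the presence of transfers, degrees $\leq d$ suffice. Both bounds are optimal for every $d$. In particular, strongly $\AA^1$-invariant abelian sheaves are strictly $\AA^1$-invariant over any field, perfect or not.
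\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Our purpose is to extend the strict $\AA^1$-invariance theorem to an arbitrary noetherian base of finite dimension, and to measure exactly what transfers contribute to it. The theory of $\mathrm{MW}$-motivic complexes of D\'eglise and Fasel rests on the fact that, over an infinite perfect field, an $\AA^1$-invariant $\mathrm{MW}$-sheaf has $\AA^1$-invariant cohomology in all degrees \cite[Theorem 3.2.9]{DF}. Our main result, Theorem \ref{thm:main}, is the following. \emph{Let $S$ be a noetherian scheme of dimension $d$ and $M$ a Nisnevich sheaf of abelian groups on $\sm_S$. If $\HH^i(-,M)$ is $\AA^1$-invariant for $i\leq d+1$, then it is so for all $i$. If $M$ has transfers, the same conclusion follows from invariance for $i\leq d$.} The transfers may be Milnor-Witt transfers, quasi-stable framed transfers, or the weaker structure of Definition \ref{df:weak}. Nothing is assumed about the singularities or the residue fields of $S$, and no prime is inverted.

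Over a field, the statement with transfers has a long history. It goes back to Voevodsky (see \cite[Lecture 24]{MVW}). D\'eglise and Fasel derive their version from the framed theorem of Garkusha and Panin \cite{GP}, which was extended to all perfect fields in \cite{DP,DKy}; see also \cite{Kol}. Imperfect fields are treated after inverting the characteristic by Suslin \cite{Sus} and Garkusha \cite{Gar}, and integrally in a preprint of Druzhinin \cite{Dru}, which we do not use. Without transfers, the case of a perfect field is a theorem of Morel (\cite[Theorem 5.46]{Mor}, see also \cite{Bac}). In positive dimension, Druzhinin, Kolderup and {\O}stv{\ae}r show that Voevodsky's statement fails over every base, and obtain a substitute in dimension one by means of an auxiliary topology \cite{DKO}. As far as we know, our statement without transfers is new both for imperfect fields and for all $d\geq1$, and our statement with transfers is new for all $d\geq 1$.

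In Section \ref{sec:supports}, we prove a vanishing result for cohomology with supports in a fibre (Proposition \ref{prop:vanishing}). It assumes invariance up to degree $n$ and concludes up to degree $n+1$, and this gain of one degree drives all our inductions. Section \ref{sec:field} deals with fields. As in Voevodsky's proof, we reduce to cohomology with supports in a divisor. Over an imperfect field this divisor need not be smooth, but it can be taken to be a fibre of a smooth morphism to the affine line, so that the vanishing result applies. The idea of using the line as a base also appears in \cite{Dru}. Neither Milnor-Witt $K$-theory nor Rost-Schmid complexes are needed. In Section \ref{sec:transfers}, we show that transfers provide the first step of the induction. Section \ref{sec:base} contains the proof of the main theorem, followed by examples showing that neither bound can be lowered in any dimension (Theorems \ref{thm:sharp1} and \ref{thm:sharp2}).

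\section*{Conventions}

A \emph{base} is a noetherian scheme $S$ of finite Krull dimension, and $\sm_S$ is the category of smooth separated $S$-schemes of finite type. Sheaves are Nisnevich sheaves of abelian groups, complexes are bounded below, and cohomology is Nisnevich cohomology. The cohomology sheaves of a complex $E$ are denoted by $\sH^i(E)$.

We extend presheaves by colimits to essentially smooth schemes, i.e.\ to cofiltered limits of smooth schemes along affine \'etale maps. Cohomology commutes with these limits. In this way we restrict sheaves along essentially smooth morphisms of bases, without changing the notation. A \emph{henselian $S$-scheme} is the henselization of a smooth $S$-scheme at a point. The stalks of a sheaf are its values on such schemes.

Three standard facts are used freely. The cohomological dimension of a noetherian scheme is at most its dimension. Direct image along a finite morphism is exact on small Nisnevich sites. Cohomology with supports in $W\subset X$ is unchanged when $X$ is replaced by an \emph{\'etale neighbourhood} of $W$, that is, by an \'etale $X'\to X$ which is an isomorphism over $W$.

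For example, let $V$ be henselian local and let $W\subset\AA^1_V$ be a closed subscheme which is finite over $V$. Then $W$ is a finite sum of henselian local schemes. If $W$ is connected, the henselization $Y$ of $\AA^1_V$ at its closed point is the limit of the affine \'etale neighbourhoods of $W$, and so $\HH^*_W(\AA^1_V,-)=\HH^*_W(Y,-)$.

\section{Cohomology with supports}\label{sec:supports}

\subsection{Reminder on $\AA^1$-invariance}

\begin{df}
A complex $E$ on $\sm_S$ is \emph{$n$-invariant} if $\HH^i(X,E)\to\HH^i(\AA^1_X,E)$ is bijective for all $X\in\sm_S$ and all $i\leq n$. It is \emph{strictly $\AA^1$-invariant} if it is $n$-invariant for all $n$. We write $\nu(E)\in\ZZ\cup\{\infty\}$ for the least $n$ such that $E$ is not $n$-invariant.
\end{df}

For a sheaf, $0$-invariant means $\AA^1$-invariant, and $1$-invariant means strongly $\AA^1$-invariant in the sense of Morel. All these properties pass to direct summands and to restrictions along essentially smooth morphisms.

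\begin{num}
The zero section provides a natural decomposition
\[
\RG(\AA^1_X,E)=\RG(X,E)\oplus\RG(X,NE),
\]
where $N$ is a triangulated endofunctor of the bounded below derived category. Thus $E$ is $n$-invariant if and only if $\sH^i(NE)=0$ for $i\leq n$. In that case the sheaf $G=\sH^{n+1}(NE)$ satisfies
\begin{equation}\label{eq:G}
\Gamma_Z(X,G)=\HH^{n+1}_Z(X,NE)
\end{equation}
for every closed subset $Z$ of an essentially smooth noetherian scheme $X$.
\end{num}

\begin{lm}\label{lm:formal}
Let $E$ be a complex on $\sm_S$.
\begin{enumerate}
\item $E$ is $n$-invariant if and only if $\tau_{\leq n}E$ is.
\item Suppose that $E$ is $n$-invariant and put $G=\sH^{n+1}(NE)$. If $\Gamma_x(\spec\OO_{X,x},G)=0$ for all $X\in\sm_S$ and $x\in X$, then $E$ is $(n+1)$-invariant.
\item Suppose that $E$ is $n$-invariant, that $q\leq n$, and that $\sH^i(E)$ is strictly $\AA^1$-invariant for $i<q$. Then $\sH^q(E)$ is $0$-invariant, and it is $1$-invariant if $q<n$.
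\item If $0\to M\to P\to Q\to0$ is an exact sequence of sheaves with $P$ strictly $\AA^1$-invariant, then $\nu(M)=\nu(Q)+1$.
\end{enumerate}
\end{lm}

\begin{proof}
The complexes in (1) have the same hypercohomology in degrees $\leq n$. For (2), a nonzero section of $G$ over $X$ gives a nonzero element of $\Gamma_x(\spec\OO_{X,x},G)$, where $x$ is a generic point of its Zariski support. Hence $G=0$.

In (3), the complex $\tau_{<q}E$ is strictly $\AA^1$-invariant, so $E'=\tau_{\geq q}E$ is $n$-invariant. We have $\HH^0(-,\sH^q(E))=\HH^q(-,E')$ and $\HH^1(-,\sH^q(E))\subset\HH^{q+1}(-,E')$. A subpresheaf of an $\AA^1$-invariant presheaf is $\AA^1$-invariant, because restriction to the zero section remains injective. Finally, (4) follows from $NM\simeq NQ[-1]$.
\end{proof}

\begin{lm}\label{lm:closed}
Let $i:Z\to S$ be a closed immersion of bases.
\begin{enumerate}
\item The functor $i_*$, defined by $i_*Q(X)=Q(X_Z)$, is exact. One has $\HH^*(X,i_*Q)=\HH^*(X_Z,Q)$, also with supports, and $\nu(i_*Q)=\nu(Q)$.
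\item An $\AA^1$-invariant sheaf $P$ on $\sm_S$ which vanishes on $\sm_{S-Z}$ is of the form $i_*Q$.
\end{enumerate}
\end{lm}

\begin{proof}
If $Y$ is a henselian $S$-scheme, then $Y_Z$ is empty or is a henselian $Z$-scheme. Every henselian $Z$-scheme arises in this way, since smooth schemes lift locally. So $i_*$ is exact and conservative. The formula for cohomology holds because $X_Z\to X$ is finite. It gives $Ni_*Q=i_*NQ$, which proves (1).

For (2), we use the localization theorem of Morel and Voevodsky (\cite[\S3, Theorem 2.21]{MV}, see also \cite[Proposition C.10]{Hoy}). It implies that the unit $\mathcal X\to i_*i^*\mathcal X$ is an equivalence for every motivic space $\mathcal X$ over $S$ whose restriction to $S-Z$ is contractible. This applies to $P$, viewed as a discrete motivic space. The functor $i^*$ preserves finite products, so $i^*P$ is a commutative group object and the unit is a homomorphism. Let $Q$ be the sheaf of connected components of $i^*P$. The resulting homomorphism $P\to i_*Q$ is bijective on stalks, since $P(Y)=\pi_0\big((i^*P)(Y_Z)\big)=Q(Y_Z)$.
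\end{proof}

\subsection{Local vanishing}

The geometric input is Gabber's presentation lemma, proved in \cite[Theorem 3.1.1]{CHK} for infinite fields and in \cite[Theorem 1.1]{HK} for finite fields.

\begin{thm}\label{thm:gabber}
Let $X$ be a smooth scheme of pure dimension $m$ over a field $k$, let $W\subset X$ be a nowhere dense closed subset, and let $x\in W$. After replacing $X$ by an open neighbourhood of $x$, there are an open $V\subset\AA^{m-1}_k$ and an \'etale morphism $\varphi:X\to\AA^1_V$ such that $W$ is finite over $V$, the restriction $\varphi|_W$ is a closed immersion, and $\varphi^{-1}(\varphi(W))=W$.
\end{thm}

The next lemma is a form of Gersten injectivity over a base, and is essentially known. The method comes from \cite{GL,CHK}; see \cite{SS,DHKY} and, for the closest statement, \cite[\S3]{BK}. We give a proof because we may assume invariance in a single degree only.

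\begin{lm}\label{lm:inj}
Let $E$ be a complex on $\sm_S$ such that $\HH^n(-,E)$ is $\AA^1$-invariant. Let $Y$ be a henselian $S$-scheme, $s\in S$ the image of its closed point, and $\xi$ the generic point of the regular local scheme $Y_s$. Then the map
\[
\HH^n(Y,E)\longrightarrow\HH^n(\spec\OO_{Y,\xi},E)
\]
is injective.
\end{lm}

\begin{proof}
We first observe that, for $V$ essentially smooth and $W\subset\AA^1_V$ finite over $V$,
\begin{equation}\label{eq:P1}
\text{the map }\HH^n_W(\AA^1_V,E)\to\HH^n(\AA^1_V,E)\text{ is zero.}
\end{equation}
Indeed, $W$ is closed in $\PP^1_V$. By excision, a class supported on $W$ extends to a class on $\PP^1_V$ which vanishes along the section $\infty$. Invariance on $\PP^1_V-\{0\}$ shows that it vanishes along the section $1$. Invariance on $\AA^1_V$ then shows that it vanishes on $\AA^1_V$.

Let now $c$ be in the kernel. We may suppose that $S$ is local with closed point $s$. Write $Y=X^h_x$, with $X$ smooth and affine of relative dimension $m$, and $X_s$ irreducible. We may choose $X$ so that $c$ comes from $\HH^n_W(X,E)$ for a closed subscheme $W$ not containing $X_s$. If $x\notin W$ we are done, so assume $x\in W$.

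Apply Theorem \ref{thm:gabber} to $(X_s,W_s,x)$ and lift the $m$ coordinate functions. After shrinking $X$, we obtain an \'etale morphism $\varphi=(\psi,t):X\to\AA^{m-1}_S\times\AA^1$ such that $\psi|_W$ is quasi-finite at $x$ and $\kappa(x)=\kappa(\varphi(x))$. Let $V$ be the henselization of $\AA^{m-1}_S$ at $\psi(x)$, and let $X'$, $W'$, $x'$ be the pull-backs of $X$, $W$, $x$ to $V$. The henselization of $X'$ at $x'$ is still $Y$.

As $V$ is henselian, the connected component $W_0$ of $x'$ in $W'$ is local and finite over $V$. The morphism $W_0\to\AA^1_V$ is unramified, with trivial residue extension at $x'$. It is therefore a closed immersion over the closed point of $V$, hence a closed immersion by Nakayama's lemma. Since $\varphi$ is \'etale and separated, $W_0$ is open and closed in $\varphi^{-1}(\varphi(W_0))$. Shrinking $X'$ around $W_0$, we may thus assume that $W'=W_0$ and that $X'$ is an \'etale neighbourhood of $W_0\subset\AA^1_V$. Excision and \eqref{eq:P1} give $c=0$.
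\end{proof}

\begin{prop}\label{prop:vanishing}
Let $S$ be a local base of dimension $\leq d$, with closed point $s$, and let $M$ be an $n$-invariant sheaf on $\sm_S$. For every henselian $S$-scheme $Y$, one has
\[
\HH^i_{Y_s}(Y,M)=0\qquad\text{for }d<i\leq n+1.
\]
\end{prop}

\begin{proof}
We may assume that $Y_s$ is nonempty; let $\xi$ be its generic point. As $i>0$, we have $\HH^i(Y,M)=0$, so our group is a quotient of $\HH^{i-1}(Y-Y_s,M)$. The complex $F$ defined by $\RG(X,F)=\RG(X-X_s,M)$ is $n$-invariant, and $i-1\leq n$. Lemma \ref{lm:inj} for $F$ gives an injection
\[
\HH^{i-1}(Y-Y_s,M)\longrightarrow\HH^{i-1}(\spec\OO_{Y,\xi}-\{\xi\},M).
\]
By flatness, $\dim\OO_{Y,\xi}=\dim S$. The scheme on the right is therefore empty or of dimension $\leq d-1<i-1$, and the target vanishes.
\end{proof}

\section{Sheaves over a field}\label{sec:field}

\subsection{A criterion for strict $\AA^1$-invariance}

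\begin{df}\label{df:P}
A sheaf $M$ on $\sm_S$ has \emph{property} (P) if the map
\[
\HH^1_W(\AA^1_V,M)\longrightarrow\HH^1(\AA^1_V,M)
\]
is zero for every henselian $S$-scheme $V$ and every closed subscheme $W\subset\AA^1_V$ finite over $V$.
\end{df}

In other words, every polar part along $W$ comes from a section of $M$ over $\AA^1_V-W$. A $1$-invariant sheaf has this property, since the target is then $\HH^1(V,M)=0$.

\begin{lm}\label{lm:divisor}
Let $K$ be a field, $z\in\AA^1_K$ a closed point, and $n\geq0$. Let $M$ be an $n$-invariant sheaf on $\sm_K$ with property \emph{(P)}. Then the complex $E_z$ on $\sm_K$ defined by
\[
\RG(X,E_z)=\RG_{z\times X}(\AA^1_X,M)
\]
is $(n+1)$-invariant.
\end{lm}

\begin{proof}
Put $U=\AA^1_K-\{z\}$. For a henselian $K$-scheme $V$, consider the exact sequence
\begin{equation}\label{eq:les}
\HH^i_{z\times V}(\AA^1_V,M)\to\HH^i(\AA^1_V,M)\to\HH^i(U\times V,M)\to\HH^{i+1}_{z\times V}(\AA^1_V,M).
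\end{equation}
The first term is the stalk of $\sH^i(E_z)$ at $V$. It is the sum of the groups $\HH^i_{Y_z}(Y,M)$, where $Y$ runs through the henselizations of $\AA^1_V$ at the closed points of $z\times V$, and $Y_z$ is the fibre of $Y\to\AA^1_K$ over $z$.

For $i=0$ these groups vanish, by Lemma \ref{lm:inj} over $K$. Each $Y$ is also a henselian scheme over the one-dimensional base $\spec\OO_{\AA^1_K,z}$, whether or not $\kappa(z)/K$ is separable. Proposition \ref{prop:vanishing} over that base shows that the groups vanish for $2\leq i\leq n+1$. Hence
\[
\tau_{\leq n+1}E_z=\sH^1(E_z)[-1],
\]
and it suffices to prove that the sheaf $\sH^1(E_z)$ is $n$-invariant.

For $1\leq i\leq n$, the second term of \eqref{eq:les} is $\HH^i(V,M)=0$, and we have just seen that the fourth is zero. So the third is zero too. It follows that the sheaf $M^U=M(U\times-)$ is the truncation $\tau_{\leq n}$ of the $n$-invariant complex $\RG(U\times-,M)$. By Lemma \ref{lm:formal}(1), $M^U$ is $n$-invariant.

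Finally, \eqref{eq:les} and property (P) give an exact sequence of sheaves
\[
0\to M\to M^U\to\sH^1(E_z)\to0.
\]
It is split by evaluation at a rational point of $U$, and one of the points $0$, $1$ lies in $U$. Thus $\sH^1(E_z)$ is a direct summand of $M^U$.
\end{proof}

\begin{thm}\label{thm:field}
Let $k$ be any field and $M$ a sheaf on $\sm_k$. The following are equivalent:
\begin{enumerate}
\item[(i)] $M$ is strictly $\AA^1$-invariant;
\item[(ii)] $M$ is strongly $\AA^1$-invariant;
\item[(iii)] $M$ is $\AA^1$-invariant and has property \emph{(P)}.
\end{enumerate}
\end{thm}

\begin{proof}
We know that (i) implies (ii) and that (ii) implies (iii). Assume (iii), and suppose that $M$ is $n$-invariant for some $n\geq0$. Put $G=\sH^{n+1}(NM)$. By Lemma \ref{lm:formal}(2) and induction on $n$, it is enough to show that $\Gamma_x(\spec\OO_{X,x},G)=0$ for every point $x$ of a smooth scheme $X$.

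If $x$ is a generic point, with residue field $L$, this group is a summand of $\HH^{n+1}(\AA^1_L,M)$. For $n\geq1$ the latter vanishes for dimension reasons. For $n=0$ it vanishes by (P), because every class is generically zero and thus has finite support.

Suppose that $x$ is not generic. Theorem \ref{thm:gabber}, applied to the closure of $x$, gives an \'etale morphism from a neighbourhood of $x$ to $\AA^m_k$ which sends $x$ to a point $x'$ with the same residue field. After a permutation, the first $r$ coordinates of $x'$ form a transcendence basis of $\kappa(x')$ over $k$. Then $x'$ is a closed point of $\AA^c_K$, where $K=k(t_1,\dots,t_r)$ and $c=m-r\geq1$. Let $z\in\AA^1_K$ be its first projection. By excision and \eqref{eq:G},
\[
\Gamma_x(\spec\OO_{X,x},G)=\Gamma_{x'}(\AA^c_K,G)\subset\Gamma_{z\times\AA^{c-1}}(\AA^c_K,G)=\HH^{n+1}(\AA^{c-1}_K,NE_z).
\]
Henselian $K$-schemes are henselian $k$-schemes, so the restriction of $M$ to $\sm_K$ satisfies the hypotheses of Lemma \ref{lm:divisor}. The last group is therefore zero.
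\end{proof}

\subsection{First consequences}

\begin{cor}\label{cor:zar}
Let $M$ satisfy the conditions of Theorem \ref{thm:field}. Then $\HH^i_{\mathrm{Zar}}(X,M)=\HH^i(X,M)$ for every $X\in\sm_k$ and every $i$.
\end{cor}

\begin{proof}
The argument is that of \cite{CHK}. A Nisnevich class of positive degree vanishes generically. By Theorem \ref{thm:gabber} and \eqref{eq:P1}, it then vanishes Zariski locally. So the higher direct images of $M$ on the Zariski site are zero.
\end{proof}

\begin{cor}
Let $\mathcal X$ be a pointed motivic space over any field. Then $\pi_i^{\AA^1}(\mathcal X)$ is strictly $\AA^1$-invariant for $i\geq2$.
\end{cor}

\begin{proof}
By a theorem of Morel, the sheaf $\pi_1^{\AA^1}$ of a pointed motivic space is strongly $\AA^1$-invariant; a proof valid over every field is given in \cite[\S2]{Bac}. Apply this to $\Omega^{i-1}\mathcal X$ and use Theorem \ref{thm:field}.
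\end{proof}

\section{Transfers}\label{sec:transfers}

\subsection{Definitions and basic properties}

We only need transfers along principal divisors in relative curves. The axioms below are modelled on Voevodsky's pretheories and on those of Druzhinin and Kolderup \cite{DK}.

\begin{df}\label{df:weak}
A \emph{framed divisor} $(C,h)$ over $T\in\sm_S$ consists of an \'etale morphism $t:C\to\AA^1_T$ in $\sm_S$ and a function $h\in\OO(C)$ whose zero scheme $Z(h)$ is finite over $T$. We also regard $t$ as a function on $C$, so that $\partial h/\partial t$ is defined.

Let $F$ be a presheaf on $\sm_S$ which takes finite sums to products. \emph{Weak transfers} on $F$ are homomorphisms $\tr_{C,h}:F(C)\to F(T)$, one for each framed divisor, subject to the following conditions.
\begin{enumerate}
\item[(T1)] They commute with base change along all morphisms $T'\to T$ of $\sm_S$.
\item[(T2)] If $e:C'\to C$ is an \'etale neighbourhood of $Z(h)$, then $\tr_{C',e^*h}\circ e^*=\tr_{C,h}$.
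\item[(T3)] If $C=C_1\sqcup C_2$, then $\tr_{C,h}(m)=\tr_{C_1,h}(m|_{C_1})+\tr_{C_2,h}(m|_{C_2})$.
\item[(T4)] If $Z(h)$ is the image of a section $a:T\to C$ and $a^*(\partial h/\partial t)=1$, then $\tr_{C,h}=a^*$.
\end{enumerate}
\end{df}

By passage to the limit, weak transfers extend to essentially smooth schemes $T$.

\begin{num}
We use the language of framed correspondences as in \cite[\S2]{DF}; the definitions make sense over any base. A framed correspondence of level $r$ from $T$ to $X$ is given by a closed subset $Z\subset\AA^r_T$ finite over $T$, an \'etale neighbourhood of $Z$, a list of $r$ functions on this neighbourhood cutting out $Z$, and a morphism from the neighbourhood to $X$. A \emph{linear framed presheaf} is a presheaf on the resulting category which is additive with respect to disjoint unions of supports. It is \emph{quasi-stable} if the correspondence $\sigma_T=(\AA^1_T,t,\mathrm{pr}_T)$ acts bijectively for every $T$. Every $\mathrm{MW}$-presheaf is a quasi-stable linear framed presheaf, by \cite[Example 2.1.11 and Proposition 2.1.12]{DF}.
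\end{num}

\begin{lm}\label{lm:framed}
An $\AA^1$-invariant quasi-stable linear framed sheaf $M$ on $\sm_S$ has weak transfers. In particular, so does an $\AA^1$-invariant $\mathrm{MW}$-sheaf.
\end{lm}

\begin{proof}
Since $M$ is a sheaf, it suffices to construct the transfers and check the axioms for affine $T$. Call $g\in\OO(C)^r$ \emph{admissible} if $(g,t):Z(h)\to\AA^{r+1}_T$ is a closed immersion. Such $g$ exist, because $C$ is quasi-affine by Zariski's main theorem and $Z(h)$ is finite over $T$. Let $u$ denote the coordinates of $\AA^r$. After removing a closed subset, $(u,t):\AA^r\times C\to\AA^{r+1}_T$ is an \'etale neighbourhood of the image of $Z(h)$, which is cut out there by $(u-g,h)$. With the projection to $C$, this defines a framed correspondence $c_g$ from $T$ to $C$. We set
\[
\tr_{C,h}=(\sigma_T^*)^{-r-1}\circ c_g^*.
\]

This does not depend on $g$. Indeed, $c_{(0,g)}=c_g\circ\sigma_T$, so we may add zeros in front of $g$. If $g$ and $g'$ are admissible of the same length, the linear homotopies joining the successive terms of
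\[
(0,g),\quad(g',g),\quad(g',g'),\quad(0,g')
\]
are admissible over $\AA^1_T$, and we conclude by $\AA^1$-invariance. Axioms (T1) and (T2) follow by pulling back $g$, and (T3) follows from linearity.

For (T4) we may take $r=0$. Put $\alpha=a^*t$. Shrinking $C$, we may assume that it is an \'etale neighbourhood of $\{t=\alpha\}$, and that $h=(t-\alpha)v$ with $a^*v=1$. Let $\lambda$ be the homotopy parameter. The function $(1-\lambda)v+\lambda$ is invertible near $Z(h)\times\AA^1$, so a first homotopy reduces us to $h=t-\alpha$. Next, pull $C$ back along $(t,\lambda)\mapsto\alpha+\lambda(t-\alpha)$. The result is an \'etale neighbourhood of $\{t=\alpha\}$ in $\AA^1_{T\times\AA^1}$ which maps to $C$. With the framing $t-\alpha$, it is a homotopy between $(C,t-\alpha,\mathrm{id})$ and $(\AA^1_T,t-\alpha,a\circ\mathrm{pr}_T)$. The framing $t-\lambda\alpha$ joins the latter to $a\circ\sigma_T$. Hence $\tr_{C,h}=a^*$.
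\end{proof}

\begin{lm}\label{lm:cohtransfers}
Let $M$ be a sheaf with weak transfers on $\sm_S$, let $\Sigma\subset S$ be closed, and let $q\geq0$. Then the sheaf associated with $X\mapsto\HH^q_{X_\Sigma}(X,M)$ has weak transfers.
\end{lm}

\begin{proof}
Let $F$ be any presheaf with weak transfers and $P$ its associated sheaf. We write $P_X$ for the restriction of $P$ to the small Nisnevich site of $X$. Given a framed divisor $(C,h)$ over $T$, put $Z=Z(h)$, and let $\iota:Z\to C$ and $p:Z\to T$ be the obvious maps.

Consider the presheaf which sends an \'etale $T$-scheme $T'$ to $\varinjlim F(C')$, where $C'$ runs through the \'etale neighbourhoods of $Z_{T'}$ in $C_{T'}$. Its natural map to $p_*\iota^{-1}P_C$ is bijective on stalks: for $T'$ henselian, both sides are the sum of the values of $F$ on the henselizations of $C_{T'}$ at the closed points of $Z_{T'}$. By (T1) and (T2), the transfers of $F$ therefore induce a morphism of sheaves
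\[
\theta:p_*\iota^{-1}P_C\longrightarrow P_T.
\]
The four axioms give, on stalks, the following four properties of $\theta$. It is compatible with pull-back along any $T'\to T$. It is unchanged when $C$ is replaced by an \'etale neighbourhood of $Z$. It is additive in disjoint decompositions of $C$. In the situation of (T4), it is the pull-back map $a^{-1}P_C\to P_T$.

As $p_*$ is exact, we may form the composite
\[
\HH^q_{C_\Sigma}(C,P)\to\HH^q_{Z_\Sigma}(Z,\iota^{-1}P_C)=\HH^q_{T_\Sigma}(T,p_*\iota^{-1}P_C)\xrightarrow{\ \theta\ }\HH^q_{T_\Sigma}(T,P).
\]
By the properties of $\theta$, these maps are weak transfers on the presheaf $X\mapsto\HH^q_{X_\Sigma}(X,P)$. The case $q=0$, $\Sigma=S$ shows that weak transfers pass from a presheaf to its associated sheaf. The lemma follows by combining this with the case $F=M$.
\end{proof}

\subsection{Polar parts}

We now show that weak transfers imply property (P). This is a variant of the \'etale excision theorems of Voevodsky and of Garkusha and Panin \cite{GP}; compare the study of the relative affine line in \cite{Dru}. The preliminary lemma adapts the classical argument for contracting components of a relative curve \cite[\S6.7]{BLR}.

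\begin{lm}\label{lm:finite}
Let $V$ be a henselian noetherian local scheme, $t:C\to\AA^1_V$ an affine \'etale morphism, and $w$ a closed point of the closed fibre of $C$. Then some affine open neighbourhood of $w$ admits a finite $V$-morphism to $\AA^1_V$.
\end{lm}

\begin{proof}
Choose a monic polynomial $\rho\in\OO(V)[t]$ vanishing at $t(w)$. Its zero scheme in $C$ is an effective Cartier divisor, quasi-finite over $V$. The connected component $D$ containing $w$ is local and finite over $V$.

By Zariski's main theorem, $C$ is open in a scheme $\bar C$ finite over $\PP^1_V$. Being proper over $V$, the divisor $D$ is closed in $\bar C$, hence is a Cartier divisor there. Let $I$ be the ideal of the reduced subscheme $\bar C-C$. It is the unit ideal near $D$, so we have exact sequences
\[
0\to I((j-1)D)\to I(jD)\to\OO_D(jD)\to0.
\]
As $D$ is affine, the maps $\HH^1(\bar C,I((j-1)D))\to\HH^1(\bar C,I(jD))$ are surjective. These are finite $\OO(V)$-modules, so the maps are bijective for large $j$. For such a $j\geq1$, there is a section $\beta$ of $I(jD)\subset\OO(jD)$ which generates $\OO_D(jD)$.

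The non-vanishing locus $C_0$ of $\beta$ in $\OO(jD)$ contains $D$ and is contained in $C$. It is affine because $C$ is. The section $\beta$ and the canonical section of $\OO(jD)$ have no common zero. They define a proper morphism $\bar C\to\PP^1_V$ for which $C_0$ is the inverse image of an affine line. The morphism $C_0\to\AA^1_V$ is proper and affine, hence finite.
\end{proof}

\begin{prop}\label{prop:P}
Over any base $S$, an $\AA^1$-invariant sheaf $M$ with weak transfers has property \emph{(P)}.
\end{prop}

\begin{proof}
Let $V$ and $W$ be as in Definition \ref{df:P}. We may suppose $W$ connected. Let $Y$ be the henselization of $\AA^1_V$ at the closed point of $W$. Then $\HH^1_W(\AA^1_V,M)$ is the cokernel of $M(Y)\to M(Y-W)$, and we must show that $M(\AA^1_V-W)$ maps onto this cokernel.

An element of $M(Y-W)$ has the form $\delta^*m$, where $t:C\to\AA^1_V$ is an affine \'etale neighbourhood of $W$, the map $\delta:Y\to C$ is the canonical one, and $m\in M(C-W)$. By Lemma \ref{lm:finite}, we may assume that there is a finite $V$-morphism $y:C\to\AA^1_V$. We write $\tau$ for the coordinate of the line containing $W$ when that line serves as a parameter space. Thus $\tau=\delta^*t$ on $Y$. We keep the letter $m$ for all pull-backs of $m$ along projections to $C-W$.

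The function $g=t-\tau$ on $C\times_V\AA^1_V$ satisfies an equation
\[
g^r+b_1g^{r-1}+\dots+b_r=0,\qquad b_j\in\OO(V)[\tau,y].
\]
Since $W$ is finite over $V$, we can choose a monic $f\in\OO(V)[y]$ which vanishes on $W\subset C$ and whose degree exceeds the degree in $y$ of every $b_j$. For an affine scheme $T$ over $\AA^1_V$ and $\gamma\in\OO(T)$, put
\[
h_\gamma=t-\tau+f(y)(y-\gamma)^2\in\OO(C\times_VT).
\]
On $Z(h_\gamma)$ we may substitute $-f(y)(y-\gamma)^2$ for $g$ in the equation above. Up to sign, this gives a monic equation for $y$ over $\OO(T)$. Hence $Z(h_\gamma)$ is finite over $T$. Moreover $h_\gamma=t-\tau$ on $W\times_VT$. So $Z(h_\gamma)$ does not meet $W\times_VT$ above the open subset $\AA^1_V-W$.

Consequently $h_0$ defines a framed divisor over $\AA^1_V-W$, whose curve is the base change of $C-W$. Let $m'\in M(\AA^1_V-W)$ be the transfer of $m$ along it. We claim that $m'$ has the same polar part as $\delta^*m$.

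Put $b=\delta^*y\in\OO(Y)$. The function $h_{\lambda b}$ defines in the same way a framed divisor over $(Y-W)\times\AA^1$, where $\lambda$ is the last coordinate. By (T1) and $\AA^1$-invariance, the restriction of $m'$ to $Y-W$ is the transfer of $m$ along $h_b$.

Let $\Delta\subset C\times_VY$ be the graph of $\delta$. Near $\Delta$, its ideal is generated by $t-\tau$ and contains $y-b$. So $h_b$ is congruent to $t-\tau$ modulo $(t-\tau)^2$ there. It follows that $Z(h_b)=\Delta\sqcup Z'$ as schemes, and that $\partial h_b/\partial t=1$ on $\Delta$. A point of $Z(h_b)\cap(W\times_VY)$ satisfies $t=\tau$. As $t$ is an isomorphism over $W$, such a point lies on $\Delta$. Thus $Z'$ is contained in
\[
C'=\big((C-W)\times_VY\big)-\Delta,
\]
and $(C',h_b)$ is a framed divisor over the whole of $Y$. Over $Y-W$, we separate $\Delta$ from $Z'$ by (T2) and (T3). Using (T4) for $\Delta$ and (T1) for $Z'$, we obtain
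\[
m'|_{Y-W}=\delta^*m+\tr_{C',h_b}(m)|_{Y-W}.
\]
The last term comes from $M(Y)$, which proves the claim.
\end{proof}

\section{Sheaves over a base}\label{sec:base}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $S$ be a noetherian scheme of finite dimension $d$, and $M$ a Nisnevich sheaf of abelian groups on $\sm_S$. Assume one of the following conditions:
\begin{enumerate}
\item $\HH^i(-,M)$ is $\AA^1$-invariant for $i\leq d+1$;
\item $\HH^i(-,M)$ is $\AA^1$-invariant for $i\leq d$, and $M$ has weak transfers (for instance, $M$ is a quasi-stable linear framed sheaf or a $\mathrm{MW}$-sheaf).
\end{enumerate}
Then $M$ is strictly $\AA^1$-invariant.
\end{thm}

\begin{proof}
The examples in (2) are covered by Lemma \ref{lm:framed}. Suppose that $M$ is $n$-invariant, where either $n>d$, or $n=d$ and $M$ has weak transfers. It suffices to prove that $M$ is $(n+1)$-invariant. Put $G=\sH^{n+1}(NM)$. Let $x$ be a point of a smooth $S$-scheme $X$, and write $X_x=\spec\OO_{X,x}$. By Lemma \ref{lm:formal}(2), we have to show that $\Gamma_x(X_x,G)=0$.

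We localize $S$ at the image $s$ of $x$, so that $S$ is local of dimension $\leq d$. Let $i:\spec\kappa(s)\to S$ be the closed immersion, and define a complex $E$ on $\sm_S$ by
\[
\RG(X',E)=\RG_{X'_s}(X',M).
\]
It sits in a triangle $E\to M\to F\to E[1]$, where $\RG(X',F)=\RG(X'-X'_s,M)$. Both $NM$ and $NF$ are concentrated in degrees $>n$, hence so is $NE$. In other words, $E$ is $n$-invariant. Its cohomology sheaves $P^q=\sH^q(E)$ vanish on $\sm_{S-\{s\}}$. They are zero for $q<0$ and, by Proposition \ref{prop:vanishing}, for $d<q\leq n+1$.

We show by induction on $q$ that $P^q$ is strictly $\AA^1$-invariant for $0\leq q\leq d$. By Lemma \ref{lm:formal}(3), it is $\AA^1$-invariant. By Lemma \ref{lm:closed}, we can write $P^q=i_*Q$ for a sheaf $Q$ on $\sm_{\kappa(s)}$ with $\nu(Q)=\nu(P^q)$.

If $q<n$, Lemma \ref{lm:formal}(3) shows that $Q$ is $1$-invariant, and Theorem \ref{thm:field} applies. Otherwise $q=n=d$ and $M$ has weak transfers. Then $P^q$ has weak transfers by Lemma \ref{lm:cohtransfers}, so it has property (P) by Proposition \ref{prop:P}. Every henselian $\kappa(s)$-scheme is the closed fibre $V_s$ of a henselian $S$-scheme $V$, and a subscheme of $\AA^1_{V_s}$ which is finite over $V_s$ is finite over $V$. By Lemma \ref{lm:closed}(1), $Q$ therefore has property (P), and Theorem \ref{thm:field} applies again.

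We conclude that $\tau_{\leq n+1}E$ is strictly $\AA^1$-invariant, so that $E$ is $(n+1)$-invariant. By \eqref{eq:G},
\[
\Gamma_x(X_x,G)\subset\Gamma_{(X_x)_s}(X_x,G)=\HH^{n+1}(X_x,NE)=0.\qedhere
\]
\end{proof}

\begin{rem}
\begin{enumerate}
\item Let $F$ be an $\AA^1$-invariant quasi-stable linear framed presheaf over an infinite field, perfect or not. Its associated sheaf is again $\AA^1$-invariant, quasi-stable and linear framed (\cite[Theorem 1.1]{GP}, with \cite{DP} in characteristic $2$). Case (2) for $d=0$ and Corollary \ref{cor:zar} then show that this sheaf is strictly $\AA^1$-invariant and that its Zariski and Nisnevich cohomology agree. This recovers the corresponding assertions of \cite[Theorem 3.2.9]{DF}, as well as the strict invariance over imperfect fields stated in \cite{Dru}.
\item The proof uses Theorem \ref{thm:field} for every residue field of $S$. Imperfect fields are thus needed even when $S$ is a smooth curve over a finite field.
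\end{enumerate}
\end{rem}

\subsection{Optimality of the bounds}

\begin{num}
We begin with transfers. That $\AA^1$-invariance alone is insufficient for $d\geq1$ is known \cite{DKO}; the point is to postpone the failure until degree $d$. Like Ayoub's counterexample to $\AA^1$-connectivity \cite{Ayo}, our example comes from $\GG_m$ and a singular hypersurface.

For $f\in\OO(S)$, let $\mathcal U_S(f)\subset\GG_m$ be the sheaf on $\sm_S$ of units congruent to $1$ modulo $f$. The zero scheme of a framed divisor over $T$ is a relative Cartier divisor, so it is finite and locally free over $T$. The norm along this scheme preserves congruences modulo $f$, and defines weak transfers on $\mathcal U_S(f)$. In the same way, norms along the zero schemes of framings make $\mathcal U_S(f)$ a linear framed sheaf on which $\sigma_T$ acts as the identity.
\end{num}

\begin{thm}\label{thm:sharp1}
Let $S$ be a regular local scheme of dimension $d\geq1$, with regular parameters $\pi_1,\dots,\pi_d$, and put $\pi_0=\pi_1+\dots+\pi_d$. The sheaf with weak transfers
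\[
M_S=\mathcal U_S(\pi_0\pi_1\cdots\pi_d)
\]
is $(d-1)$-invariant but not $d$-invariant.
\end{thm}

\begin{proof}
Over a regular base, $\GG_m=\mathcal U_S(1)$ is strictly $\AA^1$-invariant. Indeed, units and Picard groups of regular schemes are $\AA^1$-invariant, and the resolution of $\GG_m$ by rational functions and divisors shows that there is no cohomology in degrees $\geq2$.

Let $i:H\to S$ be the divisor of a regular parameter $\pi$, and let $f$ be nonzero on $H$. Then $f$ is a nonzerodivisor on every smooth $H$-scheme, and one checks on stalks that
\begin{equation}\label{eq:units}
0\to\mathcal U_S(f\pi)\to\mathcal U_S(f)\to i_*\mathcal U_H(f)\to0
\end{equation}
is exact. By induction on the number of factors and Lemma \ref{lm:closed}(1), the sheaf $\mathcal U_S(f)$ is strictly $\AA^1$-invariant whenever $f$ is a product of distinct members of a regular system of parameters.

For $d=1$, the map $1+\pi_1a\mapsto a\bmod\pi_1$ gives an exact sequence
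\[
0\to M_S\to\mathcal U_S(\pi_1)\to i_*\GG_a\to0.
\]
Since $\nu(\GG_a)=0$, Lemma \ref{lm:formal}(4) gives $\nu(M_S)=1$. For $d\geq2$, take $\pi=\pi_d$ and $f=\pi_0\cdots\pi_{d-1}$ in \eqref{eq:units}. The middle term is strictly $\AA^1$-invariant, because $\pi_0,\dots,\pi_{d-1}$ is a regular system of parameters. The outer terms are $M_S$ and $i_*M_H$. Hence $\nu(M_S)=\nu(M_H)+1=d$.
\end{proof}

\begin{num}\label{num:birational}
Without transfers we use free sheaves, which are a known source of counterexamples \cite{Cho}, together with the standard acyclicity of birational sheaves.

Let $S$ be regular and $B$ an $S$-scheme of finite type. Suppose that $B(X)\to B(U)$ and $B(X)\to B(\AA^1_X)$ are bijective for every connected $X\in\sm_S$ and every nonempty open $U\subset X$. Define $\ZZ[B](X)$ as the sum, over the connected components $X_\alpha$ of $X$, of the free abelian groups on the sets $B(X_\alpha)$. This presheaf inverts dense open immersions, so it sends each elementary distinguished square to a short exact Mayer-Vietoris sequence. By \cite[\S3, Propositions 1.4 and 1.16]{MV}, it is a sheaf with no higher cohomology. It is therefore strictly $\AA^1$-invariant.
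\end{num}

\begin{lm}\label{lm:neron}
Let $k$ be a field of characteristic different from $2$ and $3$. Let $H=\AA^{d-1}_k$ and $S=H\times\AA^1$, and let $i:H\to S$ be the zero section. For every sheaf $Q$ on $\sm_H$, the sheaf $i_*Q$ is a quotient of a strictly $\AA^1$-invariant sheaf.
\end{lm}

\begin{proof}
Let $\pi$ be the last coordinate of $S$. The plane cubic $b^2c=a^3+\pi c^3$ over $k[\pi]$ is a regular scheme, and its only singular fibre is the cuspidal cubic at $\pi=0$. Its smooth locus $\mathcal E$ is thus the N\'eron model of its generic fibre \cite[Theorem IV.6.1]{Sil}: for $X$ smooth over $k[\pi]$, every morphism from the generic fibre of $X$ to that of $\mathcal E$ extends uniquely to $X$. A rational map from a smooth variety to an elliptic curve is a morphism, and it is constant on affine lines. Hence $\mathcal E_S^r=\mathcal E^r\times_{k[\pi]}S$ satisfies the hypotheses of \ref{num:birational} for all $r$. So does each of its closed subschemes, because smooth $S$-schemes are reduced.

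Let $\mathcal E^\circ\subset\mathcal E$ be the open subset of the chart $b=1$ on which $1-3\pi c^2$ is invertible. It contains the whole fibre of $\mathcal E$ at $\pi=0$. The function $a$ defines an \'etale morphism $\mathcal E^\circ\to\AA^1_{k[\pi]}$ which is an isomorphism on that fibre.

Now let $T$ be a smooth affine $H$-scheme and $q\in Q(T)$. Embed $T$ as a closed subscheme of $\AA^r_H$. Let $B^\circ\subset(\mathcal E^\circ)^r_S$ be the inverse image of $T\times\AA^1\subset\AA^r_S$, and let $B$ be its closure in $\mathcal E^r_S$. Then $B^\circ$ is smooth over $S$, and $B_H=B^\circ_H=T$. A morphism $X\to B$ restricts to a morphism $X_H\to T$, along which we can pull back $q$. This defines a morphism of sheaves $\ZZ[B]\to i_*Q$.

The sum of these morphisms over all pairs $(T,q)$ has a strictly $\AA^1$-invariant source. It is surjective on stalks. Indeed, if $Y$ is a henselian $S$-scheme with $Y_H\neq\emptyset$, any element of $Q(Y_H)$ is the pull-back of some $q$ along a morphism $Y_H\to T$. That morphism lifts to $Y\to B^\circ$, as $Y$ is henselian and $B^\circ$ is smooth.
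\end{proof}

\begin{thm}\label{thm:sharp2}
Let $k$ be a field of characteristic different from $2$ and $3$. For every $d\geq0$, there is a sheaf on $\sm_{\AA^d_k}$ which is $d$-invariant but not $(d+1)$-invariant.
\end{thm}

\begin{proof}
We construct sheaves $Q_d$ with $\nu(Q_d)=d+1$. Let $A$ be an elliptic curve over $k$. The sheaf $\ZZ[A]$ is strictly $\AA^1$-invariant by \ref{num:birational}. Let $Q_0$ be the subsheaf generated by the morphisms which factor through $A-\{0\}$.

The stalk of $\ZZ[A]/Q_0$ at $Y$ is the free group on the morphisms $Y\to A$ which send the closed point to $0$. The canonical morphism $A^h_0\to A$ is thus a nonzero section of this quotient which vanishes at the generic point. By Lemma \ref{lm:inj}, the quotient is not $\AA^1$-invariant. Lemma \ref{lm:formal}(4) gives $\nu(Q_0)=1$.

For $d\geq1$, let $Q_d$ be the kernel of an epimorphism from a strictly $\AA^1$-invariant sheaf onto $i_*Q_{d-1}$, as provided by Lemma \ref{lm:neron}. Lemmas \ref{lm:formal}(4) and \ref{lm:closed}(1) give $\nu(Q_d)=\nu(Q_{d-1})+1=d+1$.
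\end{proof}

\begin{rem}
In particular, strong $\AA^1$-invariance does not imply strict $\AA^1$-invariance over $\AA^1_{\mathbb C}$. By Theorem \ref{thm:main}(2), the implication does hold for sheaves with weak transfers over every one-dimensional base, for example over $\spec\ZZ$.
\end{rem}

\end{document}
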